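\documentclass[10pt,twocolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{defn}{Definition}
\newtheorem{fact}{Fact}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{example}{Example}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\spn}[1]{\langle #1\rangle}

\begin{document}

\title{Optimal Encoders for Sparse Updates over Small Fields: Long MDS Codes are Reed--Solomon Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the linear encoders that convey a sparse update of a message, at the least possible cost, to a receiver holding a linear function of that message. Prakash and M\'edard identified these encoders with maximally recoverable subcodes, and for striped data with MDS codes. Recent proofs of the MDS conjecture give the smallest field $\F_q$ for striped data, and codes of length exactly $q+1$ have been classified in most cases. We classify codes of smaller length, in dimensions up to a constant multiple of $q$. For every large prime power $q$ and $q^{0.9+\delta}\le k\le q/5$, every $[n,k]$ MDS code with $n\ge q-\sqrt q/20$ is a generalized Reed--Solomon code. Over prime fields the same holds for $n\ge(1-c)q$, with an absolute constant $c>0$. Both statements follow from a theorem that carries a classification in dimension five to high dimension, without the loss of $k$ in length that the classical projection argument incurs. The proof is a counting argument, and it also shows that almost all long MDS codes of low dimension are generalized Reed--Solomon codes. Separately, we show that maximally recoverable codes with two local groups and at least three global parities need fields of size $\Omega(n^{4/3})$. This settles the cases in which Gopi, Guruswami and Yekhanin left open whether linear field size suffices.
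\end{abstract}

\section{Introduction}\label{sec:intro}

We consider a receiver that stores a linear function of a message and must follow the message as it changes in a few positions. The least amount of communication is known when the field is large. Our subject is the opposite regime. We ask which encoders remain optimal when the field is almost as small as it can be, and when a field of linear size is ruled out altogether.

\subsection{The Update Problem}

We use the point-to-point model of \cite{PM}. The receiver holds $AX$, where $X\in\F_q^n$ and $A$ is an $m\times n$ matrix of rank $m$. The source sees only $X+E$, where $E$ has Hamming weight at most $\epsilon$, and sends $H(X+E)$. The receiver must always recover $A(X+E)$. For $m>2\epsilon$ it is shown in \cite{PM} that $H$ needs at least $2\epsilon$ rows. A matrix with $2\epsilon$ rows works exactly when it generates a \emph{maximally recoverable subcode} of the row space of $A$. This means that $H=PA$ for some $P$, and that any $2\epsilon$ columns that are independent in $A$ stay independent in $H$. We call such an $H$ an \emph{optimal encoder}.

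\begin{example}\label{ex:stripe}
Suppose that a file is cut into $m$ stripes and a storage node keeps one nonzero linear combination of each stripe. Every column of $A$ is then a multiple of a unit vector. Hence $H=PA$ is optimal if and only if $P$ generates an $[m,2\epsilon]$ MDS code.
\end{example}

MDS codes also occur for every other function, because an optimal encoder restricted to $m$ independent columns of $A$ generates an $[m,2\epsilon]$ MDS code.

\subsection{Connection to Arcs}

An \emph{arc of rank $k$} is a set of at least $k$ points of $\mathrm{PG}(k-1,q)$, any $k$ of which are independent. The columns of a generator matrix of an $[n,k]$ MDS code form such an arc, and conversely. A \emph{normal rational curve} is a projective image of
\[
\{(1:t:\cdots:t^{k-1}) : t\in\F_q\}\cup\{(0:\cdots:0:1)\}.
\]
An arc is \emph{classical} if it lies on a normal rational curve. Classical arcs correspond to generalized Reed--Solomon (GRS) codes, with $\infty$ allowed as an evaluation point.

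\begin{defn}
Let $\Delta=\Delta(q)$ be the largest integer $\Delta\le q/2$ such that every arc of rank $5$ with at least $q-\Delta$ points is classical. Put
\[
\Lambda(k)=\min\{\Delta(q),\ 10^{-5}k^4/q^3\}.
\]
Let $\kappa=1/5$ for odd $q$, and $\kappa=7/25$ for even $q$.
\end{defn}

It is known that $\Delta\ge\sqrt q/5$ for large $q$, and that $\Delta\ge q/45-4$ for large primes (Section~\ref{sec:back}). Projection to rank $5$ shows that an $[n,k]$ MDS code is GRS when $n\ge q-\Delta+k-5$. Each projection loses one point, so for $k>\Delta+6$ this argument says nothing about any length $n\le q+1$.

\subsection{Summary of Results}

In the first three items, $\delta\in(0,0.1)$ is fixed and $q$ is sufficiently large.
\begin{enumerate}
\item Every $[n,k]$ MDS code with $q^{0.9+\delta}\le k\le\kappa q$ and
\[
n\ \ge\ q-\Lambda(k)/4
\]
is GRS (Theorem~\ref{thm:main}). This includes $n\ge q-\sqrt q/20$ in every characteristic. For prime $q$ we obtain all $n\ge(1-c)q$ and $5\le k\le q/5$ (Corollary~\ref{cor:prime}).
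\item Among the arcs of rank $w$ with $N$ points, where $5\le w\le 2q^{\delta}$ and $q^{0.9+\delta}\le N\le q/2$, a fraction at most $\exp(-q^{0.4})$ is not classical (Theorem~\ref{thm:count}).
\item Let $A$ be any linear function of rank $m\ge q-\sqrt q/20$, and let $q^{0.9+\delta}\le2\epsilon\le\kappa q$. The nonzero columns of any optimal encoder lie on a single normal rational curve (Corollary~\ref{cor:update}).
\item A maximally recoverable code with at least two local groups of length $\nu$, with $a\ge1$ local and $h\ge3$ global parities, needs
\[
q=\Omega_{a,h}\big(\nu^{2-2/\min(h,a+2)}\big)
\]
(Theorem~\ref{thm:two}). The proof is short and independent of the others.
\end{enumerate}

For the first result we puncture the code at random to length $N=k+w$, with $w$ small. We show that the punctured codes are almost all inequivalent, so their duals give roughly $\binom nN$ arcs of rank $w$. By the second result there are far fewer non-classical arcs than that. Some typical punctured code is therefore GRS, and this forces the whole code to be GRS.

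\subsection{Related Work}

\emph{Function Updates:} The model is due to Prakash and M\'edard \cite{PM}, who ask what can be achieved over small fields. Ghosh and Natarajan \cite{GN} give bounds and schemes whose cost depends on the field size.

\emph{Long MDS Codes:} Ball \cite{Ball} proved the MDS conjecture for prime fields. Recent preprints prove it for a linear range of dimensions in odd characteristic \cite{Fan}, in characteristic two \cite{CH}, in characteristic at least five \cite{Five}, and in general \cite{LMC}. Codes of length exactly $q+1$ are treated in \cite{Odd,Even}. We use none of these results. For shorter codes, the classification theorems we know are those of Segre, Thas, Storme, Voloch, and Ball and Lavrauw, surveyed in \cite{BLs,HT}. They reach high dimension by projection, and so they stop when $k$ is about $\Delta(q)$.

\emph{Counting Arcs:} Containers were applied to planar arcs by Roche-Newton and Warren \cite{RW}, Bhowmick and Roche-Newton \cite{BR}, and Nenadov \cite{Nen}, and to higher dimensions by Chen, Liu, Nie and Zeng \cite{CLNZ}. Our Lemma~\ref{lem:cont} follows this line of work and uses the algorithm of Kleitman and Winston \cite{KW}. That Segre's envelope gives large arcs a unique completion is also known \cite{BBT}. To our knowledge, the structure statement in Theorem~\ref{thm:count} and the use of a count to classify a single code are new.

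\emph{Maximally Recoverable Codes:} For constant $a,h$ and growing local groups, Gopi, Guruswami and Yekhanin \cite{GGY} proved superlinear lower bounds on the field size. They list two cases in which linear size remained possible: two local groups, and three local groups with $(a,h)=(1,4)$. Theorem~\ref{thm:two} excludes both for $h\ge3$; for $h\le2$ linear size is attainable \cite{GGY}. See \cite{DG} for constructions with few groups and \cite{BG} for a survey.

\vspace{0.05in}

Section~\ref{sec:back} collects facts about arcs. Section~\ref{sec:many} counts the punctured codes of one long code, and Section~\ref{sec:count} counts non-classical arcs. Section~\ref{sec:main} combines the two counts. Section~\ref{sec:two} treats local groups, and Section~\ref{sec:conc} concludes.

\vspace{0.05in}

\emph{Notation:} The span of a set $S$ of points is $\spn S$. The \emph{excess} of an arc $\cA$ of rank $k$ is $e=|\cA|-k$. For $S\subset\cA$ with $|S|\le k-2$, we write $\cA/S$ for the image of $\cA\setminus S$ in the quotient by $\spn S$. It is an arc of rank $k-|S|$ with the same excess. Taking $|S|=k-2$ gives $e\le q-1$. A set $I$ in rank $k$ \emph{covers} a point $p$ if $p$ lies in the span of at most $k-1$ points of $I$. The set of points not covered by $I$ is $\Ext(I)$. If $I$ is an arc, these are exactly the points that extend it, and $I$ is \emph{complete} when $\Ext(I)$ is empty. In Sections~\ref{sec:back}--\ref{sec:main}, $q$ is large in terms of all fixed constants.

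\section{Background on Arcs}\label{sec:back}

We rely on four known facts.

\begin{fact}[see \cite{BLs}]\label{f:dual}
For $k,w\ge2$, passing to the dual code is a bijection between the projective equivalence classes of ordered arcs with $k+w$ points in rank $k$ and those in rank $w$. An arc is classical if and only if its dual is. If $\cA$ is classical then so is $\cA/S$. An arc of rank $k$ with at least $k+2$ points lies on at most one normal rational curve.
\end{fact}

\begin{fact}[\cite{RL}]\label{f:cauchy}
Let the columns of $[\,I\mid M\,]$ form an arc of rank and excess at least $2$. The arc is classical if and only if the matrix $(1/M_{ij})$ has rank at most $2$.
\end{fact}

A line is a \emph{tangent} or a \emph{bisecant} of an arc if it contains exactly one or two of its points. Let $\sigma=1$ for even $q$ and $\sigma=2$ for odd $q$.

\begin{fact}[Segre \cite{Segre}; a proof is in \cite{BLp}]\label{f:segre}
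Let $K$ be an arc of rank $3$ with $q+2-\tau\ge\sigma\tau+2$ points. There is a form of degree $\sigma\tau$ on the dual plane that vanishes at every tangent of $K$ and at no bisecant.
\end{fact}

\begin{fact}[\cite{Thas,ST,Voloch}; see \cite{HT,BLp}]\label{f:class}
An arc of rank $5$ is classical if it has more than $q-\sqrt q/4+15/4$ points and $q$ is odd, or more than $q-\sqrt q/2+13/4$ points and $q\ge32$ is even. For odd prime $q$, an arc of rank $3$ with more than $44q/45+8/9$ points is classical.
\end{fact}

The usual projection argument takes the following form.

\begin{lem}\label{lem:glue}
Let $\cA$ have excess at least $2$, and let $E_0\cup E_1\subset\cA$ be a partition of a basis with $|E_0|\ge2$ and $E_1\neq\emptyset$. If $\cA/(E_1\setminus\{s\})$ is classical for every $s\in E_1$, then $\cA$ is classical.
\end{lem}
\begin{proof}
Write $\cA$ as $[\,I\mid M\,]$ in this basis. The $2\times2$ minors of $M$ are nonzero, so any two rows of $(1/M_{ij})$ are independent. By Fact~\ref{f:cauchy}, the rows indexed by $E_0\cup\{s\}$ have rank $2$ for each $s$. Hence two rows indexed by $E_0$ span all the rows.
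\end{proof}

It follows that an arc of rank $r\ge5$ with at least $q-\Delta+r-5$ points is classical. Fact~\ref{f:class} gives $\Delta\ge\sqrt q/5$. Together with the lemma it gives $\Delta\ge q/45-4$ for prime $q$.

For an arc of excess $e$, put
\[
\gamma=\gamma(e)=\tfrac12\big((\sigma+1)e-\sigma q\big).
\]
Note that $\gamma<e/2$. The next lemma says that a covered point stays covered after many deletions.

\begin{lem}\label{lem:robust}
Let $\Gamma$ be an arc of rank $r\ge3$ that covers a point $p\notin\Gamma$. If $Z\subset\Gamma$ and $|Z|<\gamma$, then $\Gamma\setminus Z$ covers $p$. If $r=3$, then $p$ lies on at least $\gamma$ bisecants.
\end{lem}
\begin{proof}
We may assume $\gamma>0$. First let $r=3$, so that $\tau=q-1-e$ and Fact~\ref{f:segre} applies. Since $p$ is on a bisecant, the form does not vanish on the whole pencil of lines through $p$. So $p$ is on at most $\sigma\tau$ tangents, and hence on at least $(e+3-\sigma\tau)/2\ge\gamma$ bisecants. These meet $\Gamma$ in disjoint pairs.

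For general $r$, choose $Q\subset\Gamma$ with $|Q|\le r-1$ and $p\in\spn Q$ so that $|Q\cap Z|$ is least, and take $Q$ minimal under inclusion. Then $|Q|\ge2$. Suppose $x\in Q\cap Z$, and let $y\in Q\setminus\{x\}$. Enlarge $Q\setminus\{x,y\}$ to a set $R$ of $r-3$ points, using points of $\Gamma\setminus(Z\cup Q)$. By minimality, the image of $p$ modulo $\spn R$ lies on the bisecant $xy$ of $\Gamma/R$ and differs from $x$ and $y$. It therefore lies on at least $\gamma$ bisecants, and one of them, $x'y'$, avoids $Z$. Now $R\cup\{x',y'\}$ spans $p$ and has fewer points in $Z$ than $Q$, a contradiction.
\end{proof}

If $\gamma>1$, then $\overline\Gamma=\Gamma\cup\Ext(\Gamma)$ is the only complete arc containing $\Gamma$. To see this, extend $\Gamma$ to a complete arc one point at a time. By Lemma~\ref{lem:robust} with $|Z|=1$, no step covers a new point other than the one added. We say that an arc $W\subset\Gamma$ \emph{determines} $\overline\Gamma$ if $W\cup\Ext(W)=\overline\Gamma$.

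\begin{lem}\label{lem:sample}
Fix $r\ge5$, and let $\Gamma$ be an arc of rank $r$ with $\gamma\ge q/7$. A uniformly random subset of $\Gamma$ of any given size at least $q^{1/(r-1)}\ln^2q$ determines $\overline\Gamma$ with probability at least $1-q^{-2}$.
\end{lem}
\begin{proof}
See Appendix~\ref{app:sample}.
\end{proof}

\begin{cor}\label{cor:few}
There are at most $\exp(q^{0.3})$ complete arcs of rank $5$ with at least $0.9q$ points.
\end{cor}
\begin{proof}
Each is determined by $\lceil q^{1/4}\ln^2q\rceil$ of its points, and the space has fewer than $q^5$ points.
\end{proof}

\section{Punctured Codes of a Long MDS Code}\label{sec:many}

Fix $\delta\in(0,0.1)$ and an integer $r\ge5$ with $1/(r-1)<\delta$. In this section $\cA$ is a complete arc of rank $k$ with $n\ge0.99q$ points, where $r\le k\le\kappa q$. Its excess $e$ is at least $0.79q$ for odd $q$ and at least $0.71q$ for even $q$. In both cases $\gamma(e-1)\ge q/7$. Put
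\[
w=\lceil q^\delta\rceil,\qquad N=k+w.
\]

\begin{defn}
A \emph{window} is an ordered $N$-tuple $B$ of distinct points of $\cA$. Let $S$ be the set of its first $k-r+1$ points and $W$ the set of the other $w+r-1$. For $s\in S$, let $\Gamma_s$ be the completion of the arc $\cA/(S\setminus\{s\})$, which has rank $r$. The window is \emph{good} if the image of $W$ determines $\Gamma_s$ for every $s\in S$.
\end{defn}

In a random window, once $S$ is given, $W$ is uniform in $\cA\setminus S$. Apply Lemma~\ref{lem:sample} to $\cA/(S\setminus\{s\})$ with the point $s$ removed; this arc also has completion $\Gamma_s$. A union bound over $s$ shows that at least half of the windows are good.

\subsection{Extensions of a Good Window}

A window has only $w$ points beyond a basis, yet a good one can be extended in very few ways.

\begin{lem}\label{lem:ext}
If $B$ is good, then $|B\cup\Ext(B)|\le k+q-1$.
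\end{lem}
\begin{proof}
Fix $W_0\subset W$ with $r-3$ points. The quotient by $\spn{S\cup W_0}$ is a projective line. A point $p\in\Ext(B)$ maps to a point of this line that differs from the images of the $w+2$ points of $W\setminus W_0$. It suffices to show that this map is injective on $\Ext(B)$, since then $|\Ext(B)|\le q-1-w$.

Let $p_s$ be the image of $p$ modulo $\spn{S\setminus\{s\}}$. As $B\cup\{p\}$ is an arc, $p_s$ extends the image of $W\cup\{s\}$. Since $B$ is good, $p_s\in\Gamma_s$. The arc $\Gamma_s$ contains the $r-2$ images of $W_0\cup\{s\}$, and projection from them is injective on the rest of $\Gamma_s$. So the image of $p$ on the line determines $p_s$ for every $s\in S$.

Now use a basis $S\cup W_1$ with $W_1\subset W$. All coordinates of $p$ are nonzero, and $p_s$ gives those indexed by $W_1\cup\{s\}$ up to a common factor. After one coordinate in $W_1$ is normalized to $1$, the points $p_s$ determine $p$.
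\end{proof}

\begin{lem}\label{lem:johnson}
A good window lies in at most $122$ complete arcs with $n$ points.
\end{lem}
\begin{proof}
Let $\cA_1,\dots,\cA_J$ be these arcs. For $i\ne j$, a point of $\cA_j\setminus\cA_i$ is covered by $\cA_i$ but not by $\cA_i\cap\cA_j$. Lemma~\ref{lem:robust} gives $|\cA_i\setminus\cA_j|\ge\gamma$.

Delete the first $k$ points of the window from every $\cA_i$. By Lemma~\ref{lem:ext} we obtain $e$-subsets of a set of at most $q$ points. If the point $x$ lies in $d_x$ of them, then the Cauchy--Schwarz inequality gives
\[
J(J-1)\gamma\le\sum_xd_x(J-d_x)\le J^2e(1-e/q).
\]
Thus $J\big(\gamma-e(1-e/q)\big)\le\gamma\le q/2$. With $\lambda=e/q$, the bracket equals $q(\lambda^2-\frac12)$ for even $q$ and $q(\lambda^2+\frac\lambda2-1)$ for odd $q$. In both cases it is at least $0.0041q$, so $J\le122$.
\end{proof}

\subsection{Counting Inequivalent Windows}

\begin{lem}\label{lem:aut}
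At most $n^3q^2$ projectivities preserve $\cA$.
\end{lem}
\begin{proof}
Let $g\in\mathrm{GL}_k(q)$ permute the points of $\cA$, and suppose that it fixes vectors representing three of them, $f_1,f_2,f_3$. We show that $g=1$. It then follows that at most $(n(q-1))^3$ matrices preserve $\cA$, which proves the lemma.

List the other points of $\cA$ cycle by cycle, following $g$ within each cycle, and let $J$ consist of the first $k-3$. Then $J'=J\cup gJ$ has at most $k-2$ points. Since $J\cup\{f_1,f_2,f_3\}$ is a basis, the image of $g-1$ lies in $\spn{J'}$.

Let $v$ represent a point $x\in\cA\setminus J'$. Then $v=gv-(g-1)v$ lies in $\spn{J'\cup\{gx\}}$. Any $k$ points of $\cA$ are independent, so $gx=x$, say $gv=cv$. Now $(c-1)v\in\spn{J'}$ forces $c=1$. There are at least $n-k+2\ge k$ such points $x$, and they span the space.
\end{proof}

\begin{thm}\label{thm:many}
The good windows of $\cA$ fall into at least $N!\binom nN/q^6$ projective equivalence classes.
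\end{thm}
\begin{proof}
Let $B$ be good, and let $B'$ be a window with $gB'=B$ for a projectivity $g$. Then $g\cA$ is a complete arc with $n$ points that contains $B$. By Lemmas~\ref{lem:johnson} and~\ref{lem:aut}, there are at most $122n^3q^2$ choices for $g$, and hence for $B'$. There are at least $\frac12N!\binom nN$ good windows, and $n\le2q$.
\end{proof}

\section{The Number of Non-Classical Arcs}\label{sec:count}

In this section arcs are counted as sets of points, and
\begin{equation}\label{eq:range}
5\le w\le2q^\delta,\qquad q^{0.9+\delta}\le N\le q/2,
\end{equation}
with $\delta\in(0,0.1)$ fixed. Write $\Lambda=\Lambda(N)$. Then $\Lambda\ge\sqrt q/5$, so
\begin{equation}\label{eq:gain}
\Lambda N/q\ \ge\ q^{0.4+\delta}/5.
\end{equation}
For integers $0\le x\le q$ and $0\le M\le N$ we have
\begin{equation}\label{eq:binom}
\binom{q-x}{M}\le\exp\Big(-\frac{xM}q\Big)\binom qN.
\end{equation}

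\begin{lem}\label{lem:cont}
There is a family of at most $\exp(q^{1/2+3\delta})$ pairs $(T,C)$ with the following properties.
\begin{enumerate}[1.]
\item $T$ is an ordered arc of rank $w$ with $|T|\le N/2$. The set $C$ is disjoint from $T$, has at most $q+1$ points, and lies in $\Ext(E)$, where $E$ consists of the first $w$ points of $T$.
\item Every arc $K$ of rank $w$ with $N$ points satisfies $T\subset K\subset T\cup C$ for some pair in the family.
\end{enumerate}
\end{lem}
\begin{proof}
See Appendix~\ref{app:cont}.
\end{proof}

\begin{thm}\label{thm:count}
Under \eqref{eq:range}, the number of non-classical arcs of rank $w$ with $N$ points is at most
\[
\exp\Big(-\frac{\Lambda N}{2q}\Big)\binom qN.
\]
\end{thm}

A single normal rational curve already contains $\binom{q+1}N$ arcs with $N$ points. By \eqref{eq:gain}, the non-classical fraction is therefore at most $\exp(-q^{0.4})$.

\begin{proof}
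Assign to each arc $K$ a pair $(T,C)$ from Lemma~\ref{lem:cont}, and take coordinates in the basis $E=(e_1,\dots,e_w)$. For $5\le j\le w$, put $R_j=E\setminus\{e_1,e_2,e_3,e_4,e_j\}$. Let $\pi_j$ be the projection from $R_j$, which keeps the coordinates $1,2,3,4,j$. Then $K_j=K/R_j$ is an arc of rank $5$. Call $K$ \emph{regular} if every $K_j$ lies in a complete arc with at least $0.9q$ points.

\emph{Arcs that are not regular:} Fix $(T,C)$ and put $M=N-|T|\ge N/2$. The arc $K$ is specified by the $M$-subset $K\setminus T$ of $C$. If $|C|<0.99q$, then \eqref{eq:binom} bounds the number of choices by $\exp(-N/200)\binom qN$. Assume from now on that $|C|\ge0.99q$.

Suppose that we are given at least $q/100$ disjoint subsets of $C$, each with at most five points. We claim that the number of $M$-subsets of $C$ containing none of them is at most
\begin{equation}\label{eq:avoid}
4q\exp\Big(-\frac{N^5}{24300\,q^4}\Big)\binom qN.
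\end{equation}
To see this, keep each point of $C$ independently with probability $\rho=M/|C|\ge N/(3q)$. The result contains none of the given sets with probability at most $\exp(-\rho^5q/100)$. It has exactly $M$ points with probability at least $1/(q+2)$, since $M$ is the most likely size. Finally $\binom{|C|}M\le2\binom qN$, and the claim follows.

Fix $j$. We count the $K$ for which $K_j$ lies in no complete arc with at least $0.9q$ points. Take a maximal family of disjoint $5$-subsets of $C$ whose images under $\pi_j$ are dependent. As $K_j$ is an arc, $K$ contains no member of the family. If there are at least $q/100$ members, then \eqref{eq:avoid} applies.

Otherwise, deleting the members leaves a set $C'$ of at least $0.94q$ points, which $\pi_j$ maps injectively onto an arc. Let $\Gamma$ be its completion. Then
\[
|\Gamma\setminus\pi_j(C')|\le0.06q+4,
\]
and $\Gamma$ has $\gamma\ge0.4q$. Since $K_j\not\subset\Gamma$, some $x\in K\setminus R_j$ has $p=\pi_j(x)\notin\Gamma$. There are at most $2q$ choices of $x\in T\cup C$; fix one.

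The complete arc $\Gamma$ covers $p$. Using Lemma~\ref{lem:robust} repeatedly, we find $\lceil q/100\rceil$ disjoint subsets of $C'$, each with at most four points, whose images span $p$. This is possible because fewer than $0.11q$ points of $\Gamma$ are excluded at every step. If $K$ contained one of these sets as well as $x$, then $K_j$ would not be an arc. So \eqref{eq:avoid} applies for each choice of $x$.

Now sum over $x$, $j$ and $(T,C)$. Since $N^5/q^4\ge q^{1/2+5\delta}$, the number of terms is negligible against the exponential in \eqref{eq:avoid}. The number of arcs that are not regular is thus at most
\[
\exp\Big(-\frac{10^{-5}N^5}{q^4}\Big)\binom qN\le\exp\Big(-\frac{\Lambda N}q\Big)\binom qN.
\]

\emph{Regular arcs that are not classical:} Let $K_j\subset\Gamma_j$, where $\Gamma_j$ is complete and has at least $0.9q$ points. By Lemma~\ref{lem:glue} some $K_i$ is not classical, and so $|\Gamma_i|<q-\Delta$.

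We claim that $K$ is determined by $E$, the arcs $\Gamma_j$, the index $i$, and the subset $\pi_i(K\setminus E)$ of $\Gamma_i$. Let $x\in K\setminus E$. The point $\pi_i(x)$ gives the ratio $x_1:x_2$. The arc $\Gamma_j$ contains the images of $e_3,e_4,e_j$, and projection from these is injective on the rest of $\Gamma_j$. Hence $x_1:x_2$ determines $\pi_j(x)$ for every $j$, and these determine $x$.

By Corollary~\ref{cor:few} and \eqref{eq:binom}, the number of such $K$ is at most
\[
w\,q^{w^2}\exp\Big(wq^{0.3}-\frac{\Delta(N-w)}q\Big)\binom qN.
\]
We have $\ln w+w^2\ln q+wq^{0.3}=O(q^{0.3+\delta})$. By \eqref{eq:gain}, the bound is therefore at most $\exp(-0.9\Lambda N/q)\binom qN$. Adding the two counts proves the theorem.
\end{proof}

\section{Classification of Long Codes and Optimal Encoders}\label{sec:main}

\begin{thm}\label{thm:main}
For every $\delta\in(0,0.1)$ there is a $q_0$ such that the following holds for all prime powers $q\ge q_0$. Every linear $[n,k]$ MDS code over $\F_q$ with
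\[
q^{0.9+\delta}\le k\le\kappa q\quad\text{and}\quad n\ge q-\Lambda(k)/4
\]
is a GRS code. In particular this holds when $n\ge q-\sqrt q/20$.
\end{thm}
\begin{proof}
Let $\cA$ be the corresponding arc. We may enlarge it, so assume that it is complete. Since $n\ge0.99q$, Section~\ref{sec:many} applies. Take $r$, $w$ and $N=k+w$ as in that section. Then \eqref{eq:range} holds, $N\le0.3q$, and $\Lambda=\Lambda(N)\ge\Lambda(k)$.

Suppose that no good window is classical. By Theorem~\ref{thm:many} and Fact~\ref{f:dual}, there are at least $N!\binom nN/q^6$ classes of ordered non-classical arcs of rank $w$ with $N$ points. A set of $N$ points accounts for at most $N!$ classes. So there are at least $\binom nN/q^6$ non-classical arcs of this rank and size. On the other hand,
\[
\binom nN\Big/\binom qN\ \ge\ \Big(1-\frac{\Lambda/4}{0.7q}\Big)^N\ \ge\ \exp\Big(-\frac{3\Lambda N}{8q}\Big).
\]
In view of \eqref{eq:gain}, this contradicts Theorem~\ref{thm:count}.

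Hence some good window, with parts $S$ and $W$, is classical. For $s\in S$, the image of $W$ modulo $\spn{S\setminus\{s\}}$ lies on a normal rational curve of rank $r$. This image determines $\Gamma_s$, so $\Gamma_s$ contains the whole curve and has at least $q+1$ points. By the remark after Lemma~\ref{lem:glue}, $\Gamma_s$ is classical. Thus $\cA/(S\setminus\{s\})$ is classical for every $s\in S$. Lemma~\ref{lem:glue}, with $E_1=S$ and $E_0$ any $r-1$ points of $W$, shows that $\cA$ is classical.

The last assertion follows from $\Lambda(k)\ge\sqrt q/5$.
\end{proof}

By duality, the theorem also holds with $n-k$ in place of $k$.

\begin{cor}\label{cor:prime}
There is an absolute constant $c>0$ such that, for all large primes $q$, every $[n,k]$ MDS code over $\F_q$ with $5\le k\le q/5$ and $n\ge(1-c)q$ is GRS.
\end{cor}
\begin{proof}
Take $c=10^{-14}$, and recall that $\Delta\ge q/45-4$. If $k\le q/100$, then $n\ge q-\Delta+k-5$ and projection suffices. If $k>q/100$, then $\Lambda(k)\ge10^{-13}q$ and Theorem~\ref{thm:main} applies.
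\end{proof}

We now return to the update problem, for an arbitrary function.

\begin{cor}\label{cor:update}
Let $q\ge q_0$ and $q^{0.9+\delta}\le2\epsilon\le\kappa q$, and let $A$ have rank $m\ge q-\Lambda(2\epsilon)/4$. The nonzero columns of any optimal encoder $H$ lie on one normal rational curve. Consequently, an optimal encoder can exist only if the nonzero columns of $A$ represent at most $q+1$ distinct points, any $2\epsilon$ of which are independent.
\end{cor}
\begin{proof}
If $I$ indexes a column basis of $A$, then the columns of $H$ in $I$ form an arc with $m$ points. By Theorem~\ref{thm:main} it lies on a normal rational curve. Two bases that differ in one element share $m-1\ge2\epsilon+2$ columns, so they give the same curve by Fact~\ref{f:dual}. Any two bases are joined by such exchanges, and every nonzero column lies in a basis. This proves the first statement.

Two columns of $A$ that represent distinct points lie in a common basis, so they remain distinct in $H$. Any $2\epsilon$ distinct points of the curve are independent, and so are the corresponding columns of $A$.
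\end{proof}

In the setting of Example~\ref{ex:stripe}, the matrix $P$ must therefore generate a GRS code. In this range, every optimal scheme for striped data can be decoded by Reed--Solomon syndrome decoding.

\section{Field Size for Two Local Groups}\label{sec:two}

Consider a linear code whose coordinates are split into $g\ge2$ groups of length $\nu$. Each group satisfies $a\ge1$ local checks, which define a $[\nu,\nu-a]$ MDS code, and there are $h$ global checks. The code is \emph{maximally recoverable} if it corrects every pattern of $a$ erasures in each group together with $h$ further erasures.

We combine the point sets of \cite{GGY} with a standard incidence inequality (see \cite{Haemers}), whose proof we include.

\begin{lem}\label{lem:inc}
Let $\mathcal P$ be a set of points and $\mathcal L$ a set of hyperplanes of $\mathrm{PG}(j-1,q)$, with no incidence between them. Then $|\mathcal P|\,|\mathcal L|\le q^j$.
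\end{lem}
\begin{proof}
A uniformly random linear form vanishes at each point with probability $1/q$, and these events are pairwise independent. By Chebyshev's inequality, it vanishes nowhere on $\mathcal P$ with probability at most $(q-1)/|\mathcal P|$. That probability is at least $(q-1)|\mathcal L|/q^j$.
\end{proof}

\begin{thm}\label{thm:two}
Let $h\ge3$, $\nu\ge a+h$ and $j=\min(h,a+2)$. A maximally recoverable code with these parameters satisfies
\[
q^j\ \ge\ \binom{\nu-a+j-2}{j-1}\binom{\nu-a-h+j}{j-1}.
\]
For fixed $a$ and $h$ this gives $q=\Omega(\nu^{2-2/j})=\Omega(\nu^{4/3})$.
\end{thm}
\begin{proof}
For a subset $S$ of group $i$ with $|S|\ge a$, let $Z_i(S)$ be the space of vectors supported on $S$ that satisfy the local checks. It has dimension $|S|-a$. Let $G$ be the map to $\F_q^h$ given by the global checks. Maximal recoverability implies that
\begin{equation}\label{eq:mr}
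G\text{ is injective on }Z_1(S_1)\oplus Z_2(S_2)
\end{equation}
whenever $|S_1|+|S_2|\le2a+h$.

Fix a set $R_1$ of $a+2-j$ coordinates in group $1$ and a set $R_2$ of $a+h-j$ coordinates in group $2$. We work in $V=\F_q^h/GZ_2(R_2)$, which has dimension $j$.

Each set $T$ of $j-1$ further coordinates in group $1$ gives a point $GZ_1(R_1\cup T)$ of $V$. For $T\ne T'$, the spaces $Z_1(R_1\cup T)$ and $Z_1(R_1\cup T')$ are spanned by vectors with different supports. Since $|R_1\cup T\cup T'|\le a+j$, applying \eqref{eq:mr} with $S_2=R_2$ shows that the two points differ.

Each set $U$ of $j-1$ further coordinates in group $2$ gives a hyperplane $GZ_2(R_2\cup U)$ of $V$. If $u\in U'\setminus U$, then the sum of the hyperplanes for $U$ and $U'$ contains the image of $Z_2(R_2\cup U\cup\{u\})$, which is all of $V$. So these hyperplanes are distinct.

Finally $|R_1\cup T|+|R_2\cup U|=2a+h$, so by \eqref{eq:mr} none of the points lies on any of the hyperplanes. Lemma~\ref{lem:inc} gives the bound.
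\end{proof}

\section{Conclusions}\label{sec:conc}

We showed that, in a linear range of dimensions, long MDS codes are Reed--Solomon codes at lengths below $q+1$ as well. Near the smallest possible field, this fixes the form of every optimal update encoder. We also showed that two local groups already rule out fields of linear size once there are three global parities.

These results do not determine the field size of maximally recoverable codes in general, and they leave three specific gaps. $1)$ Theorem~\ref{thm:main} does not cover $k<q^{0.9}$, where Lemma~\ref{lem:cont} has too many containers, or the middle dimensions, where Lemma~\ref{lem:johnson} fails. $2)$ The range of lengths is limited both by $\Delta(q)$ and by the term $k^4/q^3$; we have not optimized the constants, and $q_0$ is very large. $3)$ The exponent in Theorem~\ref{thm:two} stays below $2$, whereas the exponents of the known constructions grow with $h$.

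\appendices

\section{Proof of Lemma~\ref{lem:sample}}\label{app:sample}

Let $v=|\Gamma|$, so that $q/7\le v\le2q$. Fix $p\notin\overline\Gamma$; then $\Gamma$ covers $p$. All constants below depend only on $r$.

\emph{Many sets span $p$.} We claim that at least $(\gamma-2)^{r-2}$ ordered $(r-1)$-tuples of distinct points of $\Gamma$ span $p$. We prove this by induction on $r\ge3$, for every covered point outside the arc. For $r=3$ it follows from Lemma~\ref{lem:robust}. Let $r\ge4$. By the same lemma, the minimal sets of at most $r-1$ points that span $p$ have a union of size at least $\gamma$. Any four points of $\Gamma$ are independent, so $p$ lies on at most one bisecant. Hence at least $\gamma-2$ points $x$ of this union lie on no bisecant through $p$. For each of them, the image of $p$ is outside $\Gamma/\{x\}$ and is covered by it. The excess is unchanged, and the claim follows.

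\emph{Most of these sets are minimal.} Two distinct minimal sets spanning $p$ have a dependent union, which has at least $r+1$ points. So for $2\le s\le r-2$, a minimal set of size $s$ is determined by any $s-2$ of its points. There are thus at most $v^{s-2}$ of them, and they lie in at most $v^{r-3}$ sets of size $r-1$. It follows that the family $\mathcal H$ of minimal sets of size $r-1$ spanning $p$ has
\[
|\mathcal H|\ge c_1v^{r-2}
\]
for a constant $c_1>0$. No two members share $r-2$ points. Hence, for $1\le i\le r-2$, any $i$ points lie in at most $v^{r-2-i}$ members.

\emph{Sampling.} Keep each point of $\Gamma$ independently with probability $\rho=C_1v^{1/(r-1)-1}$, and let $Y$ count the members of $\mathcal H$ that are kept. Its mean is $\mu=|\mathcal H|\rho^{r-1}\ge c_1C_1^{r-1}$, and
\begin{align*}
\mathrm{Var}\,Y&\le\mu+\sum_{i=1}^{r-2}2^r|\mathcal H|\,v^{r-2-i}\rho^{2(r-1)-i}\\
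&=\mu+O\big(\mu^2/(\rho v)\big).
\end{align*}
For a large constant $C_1$, Chebyshev's inequality gives $Y>0$ with probability at least $3/4$. By Markov's inequality, at most $4\rho v$ points are kept with probability at least $3/4$. So a uniformly random set of $\lceil4\rho v\rceil$ points covers $p$ with probability at least $1/2$.

The union of $L=\lceil(r+2)\log_2q\rceil$ independent such sets fails to cover $p$ with probability at most $q^{-r-2}$. It has at most $q^{1/(r-1)}\ln^2q$ points, and can be enlarged at random to a uniform subset $W$ of the required size. A union bound over the fewer than $q^r$ points $p$ shows that $W\cup\Ext(W)\subset\overline\Gamma$ with probability at least $1-q^{-2}$. The reverse inclusion always holds.

\section{Proof of Lemma~\ref{lem:cont}}\label{app:cont}

Let $F$ be an ordered subset of $K$ with $f=\lceil w\sqrt q\rceil+w$ points. Form a graph on $\Ext(F)$ by joining distinct points $x,y$ when $F\cup\{x,y\}$ is not an arc. The set $K\setminus F$ is independent in this graph.

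\emph{Large sets contain a vertex of large degree.} Let $U\subset\Ext(F)$, and let $R$ be a random $(w-2)$-subset of $F$. Projection from $R$ maps $U$ to a line. So at least $|U|^2/(q+1)-|U|$ ordered pairs of distinct points of $U$ have the same image, and each such pair is an edge.

Fix distinct $x,y\in U$ and draw $R$ one point at a time. Let $R'$ be the set drawn so far, where $|R'|\le w-3$, and suppose that $x\notin\spn{R'\cup\{y\}}$. At most one $z\in F\setminus R'$ has $x\in\spn{R'\cup\{y,z\}}$. Indeed, two such points $z,z'$ would make $R'\cup\{y,z,z'\}$ a dependent set of at most $w$ points of the arc $F\cup\{y\}$. Hence $x$ and $y$ have the same image with probability at most $(w-2)/(f-w)\le1/\sqrt q$.

It follows that, when $|U|>q+1$, the graph induced on $U$ has average degree at least
\[
\sqrt q\,\frac{|U|-q-1}{q+1}\ \ge\ \frac{|U|-q-1}{2\sqrt q}.
\]

\emph{The algorithm.} Start with $T=F$ and $U=\Ext(F)$. While $|U|>q+1$, take a vertex $u$ of largest degree in the graph induced on $U$, breaking ties by a fixed order. If $u\notin K$, delete it from $U$. If $u\in K$, append it to $T$ and delete it and its neighbours from $U$. Let $C$ be the final set $U$. Then $T\subset K\subset T\cup C$. The run can be replayed from the ordered set $T$ alone, so $T$ determines $C$.

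Each appended point multiplies $|U|-q-1$ by at most $1-1/(2\sqrt q)$, and initially $|U|\le q^w$. So at most $2w\sqrt q\ln q+1$ points are appended, and
\[
|T|\le t:=4w\sqrt q\ln q\le N/2.
\]
The number of possible $T$ is at most $q^{wt}$. By \eqref{eq:range}, this is at most $\exp(q^{1/2+3\delta})$.

\end{document}
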